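# A vector Riemann–Hilbert approach to the lower tails of the log-gamma and O'Connell–Yor polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the lower tail large deviation principle, at speed $n^2$ and with an explicit rate function, for the log-gamma polymer in every direction and at every temperature, and for the O'Connell–Yor polymer. The Laplace transform of either partition function is the total mass of a biorthogonal ensemble with a complex weight. We analyse this ensemble through a $1\times2$ vector Riemann–Hilbert problem, following the scheme used by Wang and Zhang for Muttalib–Borodin ensembles. The main new step is a proof that the steepest descent contour never meets its own translates.

## 1 Introduction and statement of main results

### 1.1 The models

Let $d_{ij}$ be independent with density $x^{-\theta-1}e^{-1/x}/\Gamma(\theta)$ on $(0,\infty)$. The partition function of the log-gamma polymer [21] is
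$$Z=\sum_{\pi}\prod_{(i,j)\in\pi}d_{ij},$$
where $\pi$ runs over the up-right paths from $(1,1)$ to $(m,n)$. By symmetry we may take $m\ge n$. The partition function of the O'Connell–Yor polymer [19] is
$$Z=\int_{0=u_0<u_1<\dots<u_n=\tau n}\exp\Big(\sum_{j=1}^n\big(B_j(u_j)-B_j(u_{j-1})\big)\Big)\,du_1\cdots du_{n-1},$$
with independent Brownian motions $B_j$. We treat the two models together by setting
$$\text{(LG)}\quad \kappa=m/n\ge1,\ \ \theta>0,\ \ \tau=0;\qquad\quad \text{(OY)}\quad m=\kappa=\theta=0,\ \ \tau>0.$$
With $\psi=\Gamma'/\Gamma$, it is known [17, 21] that $n^{-1}\log Z\to-s_*$, where
$$s_*=\max_x\big(\kappa\psi(x)+\psi(\theta-x)+\tau x\big).\tag{1.1}$$
Here $0<x<\theta$ for (LG) and $x<0$ for (OY).

The fluctuations follow the Tracy–Widom law [2, 3, 4], and the upper tail large deviations, of speed $n$, were found in [13, 14]. The lower tail has speed $n^2$. Its rate function is known for solvable last passage percolation [15], for the KPZ equation [5, 22], and for the $q$-deformed polynuclear growth and stochastic six-vertex models [10, 11]. For (OY), bounds on moderate deviations are given in [16].

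The closest earlier work is by Claeys and Mauersberger [6]. They conjectured a lower tail rate function for (LG) with $m=n$, by a derivation that contains one heuristic step. To our knowledge, the rate function has not been established for either polymer. We determine it for both.

### 1.2 Statement of main results

For $c>0$ and $r\in\mathbb R$, let $\omega(r,c)\in(0,\pi)$ be the unique solution of
$$c\cot\omega-\omega/\pi=r.\tag{1.2}$$
Define
$$W(x,c)=\lim_{N\to\infty}\Big(c\log N-\sum_{k=0}^{N-1}\omega(x+k,c)\Big),$$
and, for $0<c<\pi/\tau$ (all $c>0$ if $\tau=0$),
$$U(x,c)=\kappa W(x,c)+W(\theta-x,c)+\tau xc,\qquad \Lambda(c)=\max_{x\in\mathbb R}U(x,c).$$
The rate function is $I(s)=0$ for $s\le s_*$, and
$$I(s)=\frac1\pi\int_{s_*}^s\sup_{c}\big(cv-\Lambda(c)\big)\,dv,\qquad s>s_*.\tag{1.3}$$
By Proposition 2.2, $I$ is real analytic on $(s_*,\infty)$, and $I''(s)=c/\pi$ where $\Lambda'(c)=s$.

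The first result concerns the Laplace transform $Q_n(s)=\mathbb E\exp(-e^{ns}Z)$.

**Theorem 1.1.** *In both models, as $n\to\infty$,*
$$\frac{d}{ds}\log Q_n(s)=-n^2I'(s)+O(1),$$
*uniformly for $(\kappa,s)$, respectively $(\tau,s)$, in compact subsets of the region $s>s_*$.*

The second result is the large deviation principle.

**Theorem 1.2.** *Consider (LG) with $\theta>0$ fixed and $m/n\to\kappa\in[1,\infty)$, or (OY) with $\tau>0$ fixed. For every $s\in\mathbb R$,*
$$\lim_{n\to\infty}\frac1{n^2}\log\mathbb P(\log Z\le-ns)=-I(s).$$

**Remark 1.3.** Let $\mu_c$ be the free convolution of the uniform law on $[-c,c]$ with the semicircle law of variance $c/\pi$. For $r>0$, (1.2) is Pastur's equation for $\omega/c=\int(r+i\eta)^{-1}d\mu_c(\eta)$. Hence
$$W(x,c)=c\int\psi(x+i\eta)\,d\mu_c(\eta),\qquad x>0.$$
Expanding in $c$ gives the Tracy–Widom tail $I(s)\sim(s-s_*)^3/(12\sigma^3)$ as $s\downarrow s_*$. Here $2\sigma^3=-\kappa\psi''(x)-\psi''(\theta-x)$ at the maximizer in (1.1).

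As we understand it, the heuristic step in [6] replaces a Fermi factor by a step function and leads to an average against the semicircle law alone. Omitting the uniform law changes $\Lambda$ by $\sigma^3c^3/3+o(c^3)$, so such a formula differs from (1.3) at order $(s-s_*)^4$. Nothing below depends on this comparison.

### 1.3 Proof strategy and methodological novelty

The Laplace transform is an $n$-fold integral with interaction $\prod_{j<k}(\lambda_j-\lambda_k)\sin\pi(\lambda_j-\lambda_k)$. We apply the vector Riemann–Hilbert (RH) method of Wang and Zhang [23], which builds on [7, 8]. The two components of the unknown live on different surfaces, here a plane and a cylinder. Local parametrices act on the vector to remove its jumps. The components are then glued into one scalar function on a sphere, which solves a small-norm problem with shifted jumps.

Our weight is complex, so no equilibrium measure locates the contour. We first rewrite the orthogonality as a vanishing condition. This allows the contour to move and gives a jump matrix like the one in [1]. The contour must also embed in the cylinder. We prove that it is always a graph, by comparing the phase function with an explicit conformal map.

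**Outline.** Section 2 introduces the auxiliary functions and the RH problem. Section 3 constructs the contour, Section 4 contains the steepest descent analysis, and Section 5 proves the theorems.

**Notations.** We write $\sigma_3=\operatorname{diag}(1,-1)$ and
$$\beta=2\pi c,\qquad t_b=\sqrt{1+2/\beta}.$$
The $+$ side of an oriented curve is on its left. We assume $n\ge2$.

## 2 Preliminaries

### 2.1 Properties of $W$ and $\Lambda$

Put $a(r)=\cot\omega(r,c)$. This is the inverse of the increasing function $r(a)=ca-\pi^{-1}\operatorname{arccot}a$, with $\operatorname{arccot}a\in(0,\pi)$. It satisfies $a(-1-r)=-a(r)$. Differentiating (1.2) gives
$$\omega_r=-\frac1{c(a^2+t_b^2)},\qquad \omega_c=-a\omega_r,\qquad \omega_{cc}=\partial_r(a^2\omega_r)=-t_b^2\,\omega_{rr}.\tag{2.1}$$

**Lemma 2.1.** *Let $x\in\mathbb R$ and $B(\zeta)=e^{i\beta\zeta-2\pi ix}(\zeta-i)/(\zeta+i)$. With sums over $a=a(x+k)$, $k\in\mathbb Z$,*
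$$\sum_a\frac1{c(a^2+t_b^2)}=\pi,\qquad \sum_a\frac{1+\zeta^2}{c(a^2+t_b^2)(\zeta-a)}=\pi\zeta+i\pi\frac{B(\zeta)+1}{B(\zeta)-1}.$$

*Proof.* The meromorphic function $i\pi(1+B)/(1-B)$ maps the upper half-plane to itself, and takes the value $i\pi$ at $i$ and at $i\infty$. On $\mathbb R$ it equals $-\pi\cot\pi(r(\zeta)-x)$. Its Nevanlinna representation is therefore
$$\sum_a\frac1{c(a^2+t_b^2)}\,\frac{1+a\zeta}{a-\zeta}.$$
Setting $\zeta=i$ gives the first identity. The second follows from $\frac{1+a\zeta}{a-\zeta}=\zeta+\frac{1+\zeta^2}{a-\zeta}$. ∎

**Proposition 2.2.** *The function $U(\cdot,c)$ has a unique maximizer $x_0$, and $x_0\ge\theta/2$ for (LG). Both $x_0$ and $\Lambda$ are real analytic in $c$ and the parameters. Moreover $\Lambda(0+)=0$, $\Lambda''>0$, and $\Lambda'$ has range $(s_*,\infty)$.*

*Proof.* For $r>0$, (1.2) reads $\omega=\arctan(c/(r+\omega/\pi))$. For large $r$ this is a contraction, also for complex parameters, and $\omega=c/r+O(r^{-3})$. So $W$ is real analytic and can be differentiated termwise. For $x>0$ the same equation gives
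$$W(x,c)=c\psi(x)+O(c^2)\quad(c\to0),\qquad W(x,c)\ge\operatorname{Im}\log\Gamma(x+ic),\tag{2.2}$$
the first locally uniformly in $x$.

By (2.1), $W_{xx}<0$ for $x\ge0$, and $W_x\to0$ as $x\to+\infty$. Lemma 2.1 gives $W_x(x,c)+W_x(-x,c)=\pi$. Hence $W_{xx}<0$ everywhere, $W_x$ decreases from $\pi$ to $0$, and $W_c$ is even in $x$. Also $W_{cc}=-t_b^2W_{xx}>0$.

It follows that $U_x=0$ has a unique, nondegenerate solution $x_0$, and that $x_0\ge\theta-x_0$ for (LG). Furthermore $\Lambda''=U_{cc}-U_{xc}^2/U_{xx}>0$. Concavity in $x$ and (2.2) give $\Lambda(c)/c\to s_*$ as $c\to0$.

For (LG), (2.2) gives $\Lambda(c)/c\ge U(\theta/2,c)/c\to\infty$ as $c\to\infty$. For (OY), the equation $W_x(-x_0,c)=\tau c$ forces $x_0\to+\infty$ as $c\to\pi/\tau$. Convexity of $W$ in $c$ then yields
$$\Lambda'(c)=\tau x_0+W_c(x_0,c)\ge\tau x_0+\psi(x_0)\to\infty.\qquad∎$$

From now on $s>s_*$, and $(x_0,c)$ solves
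$$U_x=0,\qquad U_c=s.\tag{2.3}$$
In particular $\pi I'(s)=sc-\Lambda(c)$.

### 2.2 The mapping $J$ and the function $h$

Let
$$J(t)=\beta t+\log\frac{t+1}{t-1},\quad t\notin[-1,1],\qquad b=J(t_b).$$
Its critical points are $\pm t_b$. The nonreal points where $J$ is real form, with $\pm t_b$, the closed curve
$$\gamma=\{x+iy:\ x^2=1-y^2+2y\cot\beta y,\ |y|<\pi/\beta\}.$$
It is convex, because the right-hand side is concave in $y$.

We use the following facts from [8]. The function $J$ maps the exterior of $\gamma$ conformally onto $\mathbb C\setminus[-b,b]$, preserving the sign of the imaginary part. It maps the interior, minus $[-1,1]$, conformally onto $\{|\operatorname{Im}z|<\pi\}\setminus[-b,b]$, reversing that sign.

Call the two inverses $t_1(z)$ and $t_2(z)$. On $(-b,b)$ we have $t_{1,\pm}=t_{2,\mp}$. Since $e^J$ is meromorphic, $t_2$ extends $2\pi i$-periodically, and $t_2\to\pm1$ as $\operatorname{Re}z\to\pm\infty$. Throughout, the variables are related by
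$$\lambda=x_0+\frac z{2\pi i},\qquad z=J(t),\qquad t=i\zeta.$$
For real $\zeta=a$, this means
$$\lambda=x_0+r(a)\ \ (a>0),\qquad \lambda=x_0+r(a)+1\ \ (a<0).\tag{2.4}$$

Put
$$\Phi(\lambda)=-s\lambda+\tfrac12\tau\lambda^2+\kappa\log\Gamma(\lambda)-\log\Gamma(\theta-\lambda),\qquad \Omega=e^{n\Phi}.$$
For $k\ge0$, give the point $a_k^+=a(\theta-x_0+k)$ the weight $m_a=1$. For (LG), also give $a_k^-=-a(x_0+k)<0$ the weight $m_a=-\kappa$. With $A_N=(\kappa+1)\log N-s$, define $h$ up to a constant by
$$\frac{dh}{d\zeta}=\tau c(x_0+c\zeta)+\lim_{N\to\infty}\Big(cA_N+\sum_{k<N}\Big(\frac1{\zeta-a_k^+}-\frac\kappa{\zeta-a_k^-}\Big)\Big).$$
Then $e^{nh}$ is meromorphic. It has zeros of order $n$ at $t=ia_k^+$, poles of order $m$ at $t=ia_k^-$, and no others.

**Proposition 2.3.** *The function $H=dh/d\lambda$ equals*
$$H(t)=\sum_a\frac{m_a\,k_a(t)}{c(a^2+t_b^2)},\qquad k_a(t)=\frac{1+\zeta^2}{\zeta-a}=-i\,\frac{t^2-1}{t-ia}.\tag{2.5}$$
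*For a suitable constant of integration, $g=h-\Phi(\lambda)$ is analytic at $t=\infty$, with*
$$g=-I'(s)/\lambda+O(\lambda^{-2}).\tag{2.6}$$

*Proof.* By (2.1), the equations (2.3) say
$$\sum_a\frac{m_a}{a^2+t_b^2}=\tau c^2,\qquad \lim_{N\to\infty}\Big(cA_N+\tau cx_0-\sum_{k<N}\frac{m_aa}{a^2+t_b^2}\Big)=0.$$
Therefore
$$\frac{dh}{d\zeta}=\sum_am_a\Big(\frac1{\zeta-a}+\frac{\zeta+a}{a^2+t_b^2}\Big)=\sum_a\frac{m_a(\zeta^2+t_b^2)}{(a^2+t_b^2)(\zeta-a)}.$$
Dividing by $d\lambda/d\zeta=c(\zeta^2+t_b^2)/(1+\zeta^2)$ gives (2.5).

Let $\hat\lambda=x_0+c\zeta$, so that $\hat\lambda-\lambda=1/(\pi\zeta)+O(\zeta^{-3})$. Set
$$g_N=\frac\tau2(\hat\lambda^2-\lambda^2)-\frac{\tau c}\pi+A_N(\hat\lambda-\lambda)+\sum_{k<N}\Big(\log\frac{c(\zeta-a_k^+)}{\lambda-\theta-k}-\kappa\log\frac{c(\zeta-a_k^-)}{\lambda+k}\Big).$$
By (2.4) and the univalence of $\lambda$ near infinity, all $g_N$ are analytic in one region $|\zeta|\ge R$, and they vanish at infinity. Choose $R$ different from all $|a_k^\pm|$. On $|\zeta|=R$ the derivatives of $g_N$ converge uniformly to that of $h-\Phi$. So $g_N$ converges on $|\zeta|\ge R$, and its limit fixes the constant in $h$.

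By (1.2), the coefficient of $1/(c\zeta)$ in $g_N$ is
$$\frac1\pi\Big(\tau x_0c+cA_N-\sum_{k<N}\big(\omega(\theta-x_0+k,c)+\kappa\,\omega(x_0+k,c)\big)\Big).$$
This tends to $(\Lambda(c)-sc)/\pi=-I'(s)$. ∎

### 2.3 RH formulation for the Laplace transform

By [9, Theorem 3.8] for (LG) and [18, Corollary 4.2] for (OY), for any $x>\theta$,
$$Q_n(s)=C\int_{(x+i\mathbb R)^n}\prod_{j\ne k}\frac1{\Gamma(\lambda_j-\lambda_k)}\prod_{j=1}^nv(\lambda_j)\,d\lambda_j,$$
where $C$ does not depend on $s$ and
$$v(\lambda)=e^{-ns(\lambda-\theta)+n\tau\lambda^2/2}\,\Gamma(\lambda)^m\,\Gamma(\lambda-\theta)^n.$$
The integrand decays exponentially. Since $Q_n>0$, we can normalize it to a complex measure of mass one. Let $p(\lambda)$ be the average of $\prod_j(\lambda-\lambda_j)$ under this measure. Differentiation in $s$ gives
$$\hat p(\lambda):=\frac{p(\lambda)}{(\lambda-\theta)^n}=1+\frac{(\log Q_n)'(s)}{n\lambda}+O(\lambda^{-2}).\tag{2.7}$$

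By the reflection formula, the product over $j\ne k$ is a constant times $\det(\lambda_j^{k-1})\det(e^{i\pi(n+1-2k)\lambda_j})$. Antisymmetrizing in $n+1$ variables, as in Heine's formula, gives
$$\int_{x+i\mathbb R}p(\lambda)\,e^{i\pi(n+1-2k)\lambda}\,v(\lambda)\,d\lambda=0,\qquad k=1,\dots,n.\tag{2.8}$$

The function $\Omega\hat p$ is a constant multiple of $v(\lambda)p(\lambda)\sin^n\pi(\lambda-\theta)$. Its only possible poles are those of $\Gamma(\lambda)^m$. It vanishes to order at least $n$ at $\theta+1,\theta+2,\dots$, and it grows at most polynomially on vertical lines. Define
$$F(\lambda)=\frac1{2i}\int_{x+i\mathbb R}\frac{\Omega(\mu)\hat p(\mu)}{\sin\pi(\lambda-\mu)}\,d\mu,\qquad 0<x<\operatorname{Re}\lambda<x+1.\tag{2.9}$$

**Lemma 2.4.** *The function $F$ extends analytically off the poles of $\Gamma(\lambda)^m$, and*
$$F(\lambda)+F(\lambda+1)=\Omega(\lambda)\hat p(\lambda).\tag{2.10}$$
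*It vanishes to order at least $n$ at $\theta+1,\theta+2,\dots$.*

*Proof.* Moving the line of integration across $\mu=\lambda$ gives (2.10), and hence the extension. Now take $\theta<x<\theta+1$. For $k<n$, the function
$$\sin^n\pi(\mu-\theta)\ \partial_\lambda^k\frac1{\sin\pi(\lambda-\mu)}\Big|_{\lambda=\theta+1}$$
is a homogeneous polynomial of degree $n-1$ in $e^{\pm i\pi\mu}$. So $F^{(k)}(\theta+1)=0$ by (2.8). The other zeros follow from (2.10). ∎

Let $\Sigma$ be a Lipschitz graph over the real $z$-axis that contains $[-b,b]$, oriented from left to right. The shift $z\mapsto z+2\pi i$ corresponds to $\lambda\mapsto\lambda+1$. Set
$$Y_1=\begin{cases}\hat p(\lambda),&z\text{ below }\Sigma,\\ F(\lambda+1)/\Omega(\lambda),&z\text{ above }\Sigma.\end{cases}$$
Set $Y_2=F(\lambda)$ between $\Sigma$ and $\Sigma+2\pi i$, and extend it antiperiodically. By Lemma 2.4, $Y=(Y_1,Y_2)$ satisfies the following conditions.

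**RH problem 2.5.**

1. $Y_1$ is analytic off $\Sigma$, apart from a possible pole at $\lambda=\theta$. The function $Y_2$ is analytic off $\Sigma+2\pi i\mathbb Z$.
2. On $\Sigma$,
$$Y_+=Y_-\begin{pmatrix}0&\Omega\\-\Omega^{-1}&1\end{pmatrix}.$$
3. As $z\to\infty$ below $\Sigma$, $Y_1$ has the expansion (2.7).
4. $Y_2(z+2\pi i)=-Y_2(z)$.

We estimate this particular solution, so uniqueness is not needed.

## 3 Construction of the contour

Using a branch of $h$ in $\operatorname{Re}t>0$, define
$$\phi(z)=h(t_1(z))-h(t_2(z)),\qquad \chi=2\pi i\phi.$$
We need these functions near $(0,b]$ and in $\Pi=\{\operatorname{Re}z>b\}$. They satisfy
$$\operatorname{Re}\phi=\frac{\operatorname{Im}\chi}{2\pi},\qquad \chi'=H(t_1)-H(t_2).$$
In the left half-plane put $\phi(z)=\overline{\phi(-\bar z)}$. By symmetry, $e^{n\phi}=e^{nh(t_1)-nh(t_2)}$ there too.

**Proposition 3.1.**

(a) *$\operatorname{Re}\phi_+$ is negative and increasing on $(0,b)$.*

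(b) *$\chi(z)/(z-b)^{3/2}$ is analytic at $b$, and its value there has positive real part.*

(c) *There is an analytic graph $\ell$ over $(b,\infty)$, starting at $b$, on which $\chi>0$ and $\operatorname{Re}\chi'>0$.*

Put $\delta=t_1-t_2$ and
$$K_a=k_a(t_1)-k_a(t_2)=-i\delta\Big(1+\frac{1+a^2}{(t_1-ia)(t_2-ia)}\Big).\tag{3.1}$$
We distinguish Case I, $x_0\le\theta+\frac12$, from Case II, $x_0>\theta+\frac12$.

In Case I all $a_k^+$ are nonnegative. In Case II, apply Lemma 2.1 with $x=\theta-x_0$. It replaces the points $a_k^+$ in (2.5) by the negative points $a(\theta-x_0+k)$, $k<0$, with weight $-1$. The term containing $B$ depends only on $e^{J(t)}$, so it cancels in $\chi'$. Thus
$$\chi'=\sum_a\nu_aK_a\quad\text{(Case I)},\qquad \chi'=\sum_a\nu_aK_a-i\pi\delta\quad\text{(Case II)},\tag{3.2}$$
with real coefficients such that $a\nu_a>0$ whenever $a\ne0$.

### 3.1 A comparison map

Let $A(t)=t-1/t$ and
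$$w(z)=\beta\Big(\frac{t_1^2-t_2^2}2-t_b^2\log\frac{t_1}{t_2}\Big),\qquad w'=A(t_1)-A(t_2)=\delta\Big(1+\frac1{t_1t_2}\Big).$$
Let $\mathcal S=\{z\in\overline\Pi:\operatorname{Re}w\ge0\}$. Write $t_j=x_j+iy_j$ and $u_j=(t_j-1)/(t_j+1)$, and define $u_b$ likewise.

**Lemma 3.2.** *The map $w$ is a homeomorphism from $\mathcal S$ onto the closed right half-plane, conformal in the interior, and $\mathcal S\setminus\{b\}\subset\Pi$. For $z\in\mathcal S$ with $\operatorname{Im}z>0$,*
$$0<\arg w'\le\arg w.\tag{3.3}$$
*Throughout $\mathcal S$,*
$$\beta|y_2|\le1/t_b,\qquad |y_1|<x_1,\qquad y_1^2\le2(x_1-t_b)^2+2y_2^2.\tag{3.4}$$

*Proof.* On the line $\operatorname{Re}t=t_b$ we have $\operatorname{Re}J\le b$. By connectedness, $x_2<t_b<x_1$ in $\Pi$. Since $u_j=e^{\beta t_j-z}$, it follows that $|u_2|<u_b$. So $t_2$ lies in the disc with diameter $[1/t_b,t_b]$, whose radius is $1/(\beta t_b)$. As $A(t_2)=4u_2/(1-u_2^2)$, we also have
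$$|A(t_2)|<A(t_b)=\frac2{\beta t_b}<\operatorname{Re}A(t_1).$$
Hence $\operatorname{Re}w'>0$, and $w$ is injective on the convex set $\Pi\cup\{b\}$.

Next, $\operatorname{Im}w'>0$ for $z\in\overline\Pi$ with $\operatorname{Im}z>0$. If $\operatorname{Im}z\le\pi$, this follows from $y_1>0\ge y_2$. Otherwise $\beta y_1>\operatorname{Im}z>\pi$, so $\operatorname{Im}A(t_1)>\pi/\beta>|A(t_2)|$.

Thus $\operatorname{Re}w$ decreases strictly with $|\operatorname{Im}z|$, and it is negative on $\partial\Pi\setminus\{b\}$. Since $w\sim z^2/(2\beta)$ at infinity, the mapping assertion follows. In the first quadrant of the $w$-plane, $\arg w-\arg w'$ is bounded and harmonic with nonnegative boundary values. This proves (3.3).

Finally, $\operatorname{Re}w=\frac\beta2(E(t_1)-E(t_2))$, where
$$E(t)=\operatorname{Re}t^2-t_b^2-t_b^2\log(|t|^2/t_b^2).$$
The inequality $\log X\le X-1$ gives $E(t_2)\ge-2y_2^2\ge-t_b^2/2$. For $X\ge1$ we have $\log X\ge0$ and $\log X\ge(X-1)-(X-1)^2/2$. With $X=x_1/t_b$ these give
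$$E(t_1)\le x_1^2-y_1^2-t_b^2,\qquad E(t_1)\le2(x_1-t_b)^2-y_1^2.$$
The last two inequalities in (3.4) follow. ∎

**Lemma 3.3.** *On $\mathcal S$ we have $a\operatorname{Re}(K_a/w')>0$ for all real $a\ne0$. The function $\operatorname{Re}(-i\delta/w')$ is odd in $\operatorname{Im}z$, and positive for $\operatorname{Im}z>0$.*

*Proof.* By conjugation we may assume $\operatorname{Im}z\ge0$. Write $X=\beta\delta=\xi+i\eta$ and $\nu=\arg(t_1t_2)$. From $u_1/u_2=e^X$ we get
$$t_1t_2=1+\beta^{-1}X\coth(X/2).\tag{3.5}$$
If $\operatorname{Im}z>0$, the preceding proof shows that $\xi,\eta>0$. The imaginary part of (3.5) then has the sign of $\eta\sinh\xi-\xi\sin\eta$, which is positive. This proves the second assertion, because
$$\operatorname{Re}(-i\delta/w')=\operatorname{Im}(t_1t_2)/|1+t_1t_2|^2.$$

For the first assertion, put
$$q=\frac{t_1+t_2}{1+t_1t_2}=\frac{1-u_1u_2}{1+u_1u_2}=\varrho e^{i\mu},\qquad L=-\log|u_1u_2|>0.$$
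Then
$$\frac{K_a}{w'}=\frac{-i(1-iaq)}{(1-ia/t_1)(1-ia/t_2)}.$$
Multiplying out shows that $a\operatorname{Re}(K_a/w')$ is a positive multiple of
$$\cos(\mu-\nu)+a(\varrho-\varrho^{-1})\sin\nu+a^2\cos(\mu+\nu).$$
This quadratic has discriminant $(\varrho+\varrho^{-1})^2\sin^2\nu-4\cos^2\mu$, and its outer coefficients add up to $2\cos\mu\cos\nu$. Also $2\cos\mu/(\varrho+\varrho^{-1})=\tanh L$. It therefore suffices to prove
$$0\le\nu<\pi/2,\qquad \tan\nu<\sinh L.\tag{3.6}$$
This is clear for real $z$. For $\operatorname{Im}z>0$ we know that $\nu>0$, that $\arg t_1<\pi/4$, and that
$$L>-\log|u_2|>\xi>\beta(x_1-t_b).$$

Suppose $\operatorname{Im}z>\pi$. Then $\beta y_1>\pi$, so (3.4) gives $\xi>\sqrt{\pi^2/2-1}$, and hence $\sinh\xi>3$. Therefore
$$|\tan\arg t_2|\le\frac{2|u_2|}{1-|u_2|^2}<\frac13.$$
It follows that $\nu<\pi/4+\arctan\frac13=\arctan2$, and (3.6) holds.

Suppose $0<\operatorname{Im}z\le\pi$. Then $y_2\le0$, so $\nu<\pi/4$, and we may assume $\sinh L<1$. In that case $\xi<1$ and $u_b>e^{-L}>1/3$, so $t_b>2$. By (3.4),
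$$\eta\le\sqrt{5/2}+1/2<2.1.$$
The product formula for $\coth$ gives
$$\arg\big(X\coth(X/2)\big)=\sum_{j\ge1}(-1)^{j-1}\arg(j^2\pi^2+X^2)\le\arg(\pi^2+X^2).$$
By (3.5), $\tan\nu\le2\xi\eta/(\pi^2-\eta^2)<\xi<\sinh L$. ∎

**Lemma 3.4.** *In Case II, $\operatorname{Im}\chi(z)<0$ for real $z>b$.*

*Proof.* Put
$$\tilde H=H-\pi\cot\pi(\lambda-\theta),\qquad f(\lambda)=\tau\lambda+\kappa\psi(\lambda)+\psi(\lambda-\theta).$$
The cotangent cancels the poles $ia_k^+$ of $H$. By (2.4), the remaining poles of $\tilde H$ lie outside $\gamma$ and have the same principal parts as those of $f(\lambda)$. By (2.6) and the reflection formula for $\psi$, the difference $\tilde H-f$ is bounded at infinity. Cauchy's formula inside and outside $\gamma$ gives
$$\chi'(z)=f\Big(x_0+\frac z{2\pi i}\Big)-\frac1{2\pi i}\oint_\gamma f\Big(x_0+\frac{J(t)}{2\pi i}\Big)\Big(\frac1{t-t_2}-\frac1{t-t_1}\Big)dt.$$
Taking the second divided difference of $J(t)=\beta t+\int_{-1}^1(t-v)^{-1}dv$, we find
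$$\frac1{t-t_2}-\frac1{t-t_1}=\frac{\delta}{z-J(t)}\int_{-1}^1\frac{dv}{(t-v)(t_1-v)(t_2-v)}.$$
Here $t_1>t_2>1$. The contributions of $d\log|t-v|$ from conjugate arcs of $\gamma$ cancel, and $d\arg(t-v)>0$ by convexity. So the contour integral is an average of $f(x_0+x/2\pi i)$ against a probability measure on $-b\le x\le b$.

We have $\operatorname{Re}\psi'(\frac12+iy)=\pi^2/(2\cosh^2\pi y)$. By the maximum principle, $\operatorname{Re}\psi'>0$ on $\operatorname{Re}\lambda\ge\frac12$. Hence $\operatorname{Im}f(x_0+x/2\pi i)$ is strictly decreasing in $x$, and $\operatorname{Im}\chi'(z)<0$. ∎

### 3.2 Proof of Proposition 3.1

(a) On the upper side of $(0,b)$, $t_1$ lies in the first quadrant and $t_2=\bar t_1$. By (3.1), $\operatorname{Im}K_a$ has the sign of $a$, while $-i\delta$ is real. So (3.2) gives $\operatorname{Im}\chi_+'>0$. Since $\chi(b)=0$, the claim follows.

(b) The function $\chi'$ is analytic and odd in $(z-b)^{1/2}$, and $w'$ is asymptotic to a positive multiple of $(z-b)^{1/2}$. By Lemma 3.3, $\operatorname{Re}(\chi'/w')>0$ at $b$.

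(c) Regard $G=\chi'/w'$ as a function of $w$ in the closed right half-plane. It is continuous, and it is bounded because $\chi'=\Phi'(\lambda)+O(1)=O(z)$ in $\mathcal S$. With $\rho(\sigma)=\operatorname{Re}G(i\sigma)$ and a real constant $C$,
$$G(w)=iC+\frac1\pi\int_{\mathbb R}\Big(\frac1{w-i\sigma}-\frac{i\sigma}{1+\sigma^2}\Big)\rho(\sigma)\,d\sigma,\qquad \chi=\int_0^wG.$$
By Lemma 3.3, $\rho>0$ in Case I. In Case II, $\rho$ is a positive function plus an odd function that is positive for $\sigma>0$.

In the interior of $\mathcal S$, consider
$$M=(\operatorname{Re}w)^2\frac{\partial}{\partial\operatorname{Im}z}\frac{\operatorname{Im}\chi}{\operatorname{Re}w}=\operatorname{Re}\chi'\operatorname{Re}w+\operatorname{Im}\chi\operatorname{Im}w'.$$
Imaginary constants in $G$ contribute nothing to $M$. With $\alpha=\arg(w-i\sigma)\in(-\frac\pi2,\frac\pi2)$, we obtain $M=\pi^{-1}\int M_\sigma\,\rho(\sigma)\,d\sigma$, where
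$$M_\sigma=\operatorname{Re}w'\cos^2\alpha+\operatorname{Im}w'\Big(\alpha+\sin\alpha\cos\alpha+\frac\pi2\operatorname{sgn}\sigma\Big).$$

Let $\operatorname{Im}z\ge0$. For $\sigma>0$ the bracket is positive, so $M_\sigma>0$. For $\sigma<0$ we have $\alpha>\arg w\ge\arg w'$ by (3.3). Using $\pi/2-\alpha<\cot\alpha$, we get
$$M_\sigma\ge\cos^2\alpha\,(\operatorname{Re}w'-\operatorname{Im}w'\cot\alpha)>0.$$
Also $M_\sigma\ge M_{-\sigma}$ for $\sigma>0$, because $\cos^2\alpha$ is no smaller at $\sigma$ than at $-\sigma$, and the bracket is negative at $-\sigma$. Hence $M>0$ for $\operatorname{Im}z\ge0$ in both cases. In Case I, conjugating the argument gives $M>0$ for $\operatorname{Im}z<0$ too.

For $x>b$, the set $\mathcal S\cap\{\operatorname{Re}z=x\}$ is a bounded segment. At its endpoints $w=i\sigma$ and $\operatorname{Im}\chi=\int_0^\sigma\rho$. So $\operatorname{Im}\chi>0$ at the upper endpoint. In Case I, $\operatorname{Im}\chi<0$ at the lower endpoint. In Case II, it is negative at the midpoint, by Lemma 3.4.

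Between these two points $\operatorname{Im}\chi$ has exactly one zero, since $M>0$. At that zero $\operatorname{Re}\chi'=M/\operatorname{Re}w>0$. By the implicit function theorem the zeros form an analytic graph $\ell$. Along it, $d\chi$ is real and $d\operatorname{Re}z=\operatorname{Re}(1/\chi')\,d\chi$, so $\chi$ increases from $0$. ∎

### 3.3 The contours $\Sigma$ and $\Sigma_\pm$

By (3.4), $|\arg z|\le\pi/4+o(1)$ on $\ell$ at infinity. There we have $\operatorname{Re}\phi=\operatorname{Re}\Phi+O(1)$ and
$$\chi'=\tau\lambda+(\kappa+1)\log|\lambda|+O(1).\tag{3.7}$$
For (LG) this gives $\arg\chi'\to0$. For (OY), $\operatorname{Re}\phi=0$ gives $\operatorname{Re}\lambda^2=o(|\lambda|^2)$, and then $\operatorname{Re}\chi'>0$ gives $\arg\lambda\to-\pi/4$. In both models $\ell$ has bounded slope, and $\operatorname{Re}\chi'\ge\log|z|$ for large $z$ within bounded distance of $\ell$.

Let $\Sigma$ consist of $[-b,b]$, $\ell$, and the image of $\ell$ under $z\mapsto-\bar z$. Obtain $\Sigma_\pm$ by moving each $z\in\Sigma$ with $|\operatorname{Re}z|>b$ to
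$$z\pm i\varepsilon\min(|\operatorname{Re}z|-b,1),$$
with $\varepsilon>0$ small. We call the moved parts the lips. Fix small discs centred at $\pm b$.

Since $\partial\operatorname{Re}\phi/\partial\operatorname{Im}z=\operatorname{Re}\chi'/2\pi$ in $\Pi$, there is $c_1>0$ such that, outside the discs,
$$\pm\operatorname{Re}\phi\ge c_1\log(2+|z|)\ \text{ on the lips of }\Sigma_\pm,\qquad \operatorname{Re}\phi_+\le-c_1\ \text{ on }(-b,b).\tag{3.8}$$
The curve $\ell$ is the noncritical level curve leaving $b$ with $\chi>0$, so it depends continuously on the parameters. Together with (3.7), this makes all these choices and bounds uniform on compact parameter sets.

## 4 Asymptotic analysis of the RH problem for $Y$

### 4.1 First transformation: $Y\to T$

Define
$$T=\big(\Omega Y_1e^{-nh(t_1)},\ Y_2e^{-nh(t_2)}\big).$$
We check that $T$ has no poles, even on the contour. By (2.4), at $t=ia$ the factor multiplying $e^{-nh}$ is $\pm F$ or $\Omega\hat p$, evaluated at $x_0+r(a)+1$. For $a=a_k^+$ this point is $\theta+k+1$, where both functions vanish to order at least $n$. For $a=a_k^-$ it is $-k$, and the zero of $e^{-nh}$ cancels the pole of $\Omega\hat p$.

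The jump matrix of $T$ is
$$\begin{pmatrix}0&1\\-1&e^{n\phi_+}\end{pmatrix}\quad\text{on }(-b,b).$$
On the rest of $\Sigma$ it is
$$\begin{pmatrix}0&e^{n\phi}\\-e^{-n\phi}&1\end{pmatrix}=L_-L_+,\qquad L_-=\begin{pmatrix}1&e^{n\phi}\\0&1\end{pmatrix},\quad L_+=\begin{pmatrix}1&0\\-e^{-n\phi}&1\end{pmatrix}.$$

### 4.2 Second transformation: $T\to S$

Put $S=TL_-$ between $\Sigma_-$ and $\Sigma$, put $S=TL_+^{-1}$ between $\Sigma$ and $\Sigma_+$, and put $S=T$ elsewhere. Here and below, changes to the second component are extended antiperiodically.

Then $S$ has the jumps $L_\pm$ on the lips of $\Sigma_\pm$, and the same jump as $T$ on $(-b,b)$. By (2.10),
$$S_1=e^{-nh(t_1)}\begin{cases}\Omega\hat p,&\text{below }\Sigma_+,\\F(\lambda+1),&\text{above }\Sigma_+,\end{cases}$$
and $S_2=e^{-nh(t_2)}F(\lambda)$ between $\Sigma_-$ and $\Sigma_-+2\pi i$.

**Lemma 4.1.** *For fixed $n$, $S$ is bounded, and $S_1\to1$ uniformly as $z\to\infty$.*

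*Proof.* Only large $z$ need attention. Let $z$ lie between $\Sigma_-$ and $\Sigma_-+2\pi i$. Deform the line in (2.9) to the image of $\Sigma$ in the $\lambda$-plane. If necessary, add a bounded detour to the left, so that the path passes between $\lambda-1$ and $\lambda$ at a fixed distance from both.

The deformation is legitimate. At large heights, $\operatorname{Re}\Phi'>0$ between the two paths. So $|\Omega|$ is monotone on horizontal segments and is polynomially bounded there, while the kernel decays exponentially. On the new path $\Omega\hat p$ is bounded. Hence $F$ is bounded in the strip, and so is $S_2$.

Above $\Sigma_+$, the function $\tilde F(\lambda)=F(\lambda+1)/\Omega(\lambda)$ is analytic, and
$$\tilde F(\lambda)=\hat p(\lambda)-\frac{F(\lambda)}{\Omega(\lambda)}=\hat p(\lambda)-\frac{\Omega(\lambda-1)}{\Omega(\lambda)}\tilde F(\lambda-1).\tag{4.1}$$
As $\lambda\to\infty$ in this region,
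$$\frac{\Omega(\lambda-1)}{\Omega(\lambda)}=\frac{e^{ns-n\tau(\lambda-1/2)}}{(\lambda-1)^m(\theta-\lambda)^n}\to0.$$
Between $\Sigma_+$ and $\Sigma_++2\pi i$ we have $|\Omega|\to\infty$. There, either $F(\lambda)$ or $F(\lambda)-(\Omega\hat p)(\lambda-1)$ is bounded, by the first part. So $\tilde F\to1$ in that strip.

Induction on the number of unit steps in (4.1) now shows that $\tilde F$ is bounded above $\Sigma_+$. A further use of (4.1) gives $\tilde F\to1$. Finally, $\Omega e^{-nh(t_1)}\to1$ by (2.6). ∎

### 4.3 Local parametrices around $\pm b$

By Proposition 3.1(b), $f_b=(3\chi/8\pi)^{2/3}$ is conformal near $b$, with $|\arg f_b'(b)|<\pi/3$, and it is positive on $\ell$. Put $X=n^{2/3}f_b(z)$, so that $n\phi/2=-\frac23iX^{3/2}$. Powers of $X$ are cut along the image of $(-b,b)$.

With $\Psi$ and $\mathsf A$ from Appendix A, define in the disc around $b$
$$P=\mathsf A^{-1}X^{\sigma_3/4}\,\Psi\,e^{-n\phi\sigma_3/2}.$$
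By (A.1), $P=I_2+O(1/n)$ on the boundary circle. Around $-b$ we use $\overline{P(-\bar z)}$.

Set $V=SP^{-1}$ in the discs and $V=S$ outside. The functions $Se^{n\phi\sigma_3/2}$ and $\Psi$ have the same constant jumps and are bounded at $b$. Hence $Se^{n\phi\sigma_3/2}\Psi^{-1}$ is analytic in the disc, and $V$ is an analytic row vector times $X^{-\sigma_3/4}\mathsf A$. So $V=O(|z\mp b|^{-1/4})$ at $\pm b$, and its only jump inside the discs is
$$J_0=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\quad\text{on }(-b,b).$$

Let $\mathcal T$ consist of the two circles and the parts of $\Sigma_\pm$ outside the discs. Let $\Delta$ be the jump matrix of $V$ minus $J_0$ on the interval, and minus $I_2$ on the rest of $\mathcal T$. By (3.8),
$$\|\Delta\|_{L^1(\mathcal T)}+\|\Delta\|_{L^2(\mathcal T)}+\|\Delta\|_{L^\infty(\mathcal T)}=O(1/n).\tag{4.2}$$

### 4.4 Final transformation

Let
$$N(t)=\Big(\frac{J'(t)}\beta\Big)^{1/2}=\Big(\frac{t^2-t_b^2}{t^2-1}\Big)^{1/2},$$
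with cuts $[-t_b,-1]\cup[1,t_b]$ and $N(\infty)=1$. Define the scalar function
$$R(t)=\begin{cases}N(t)V_1(J(t)),&t\text{ outside }\gamma,\\-\operatorname{sgn}(\operatorname{Im}t)\,N(t)V_2(J(t)),&t\text{ inside }\gamma.\end{cases}$$
On the cuts of $N$, the two sign changes cancel. On $(-1,1)$, antiperiodicity of $V_2$ cancels the sign factor. The jump $J_0$ of $V$ corresponds to continuity of $R$ across $\gamma$.At $\pm t_b$, $R$ is bounded and hence analytic. By Lemma 4.1, $R=O(|t\mp1|^{-1/2})$ at $\pm1$, and $R\to1$ at infinity.

Thus $R$ jumps only on $\hat{\mathcal T}=t_1(\mathcal T)\cup t_2(\mathcal T)$. Its jump $j=R_+-R_-$ is, up to sign, $N$ times a component of $V_-\Delta$. This is a shifted jump condition, since $V_-(z)$ involves $R$ at both $t_1(z)$ and $t_2(z)$. We have
$$|N(t)|^2\,|dt|=|dz|/\beta.\tag{4.3}$$
By Lemma 4.1 and (4.2), $j\in L^1\cap L^2$ for large $n$. Small circles around $\pm1$ contribute nothing to Cauchy's formula, so
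$$R(t)=1+\frac1{2\pi i}\int_{\hat{\mathcal T}}\frac{j(t')}{t'-t}\,dt'.\tag{4.4}$$

The contour $\hat{\mathcal T}$ is a finite union of Carleson curves with uniformly bounded constants. Indeed, near $\pm1$ it is a conformal image of the image of Lipschitz graphs under $e^{\mp z}$. By David's theorem [12], the boundary values of the Cauchy integral are bounded operators on $L^2(\hat{\mathcal T})$, with norms controlled by these constants. Therefore $\|R_\pm-1\|_2\le C\|j\|_2$.

On $\mathcal T$, write $V_-=V^0+V^1$, where $V^0$ corresponds to $R\equiv1$. The entries of $V^0$ are $\pm1/N$, which are bounded on the contour. By (4.3), $\|V^1\|_2\le C\|j\|_2$. Using (4.3) again,
$$\|j\|_2\le C\|\Delta\|_2+C\|\Delta\|_\infty\|j\|_2.$$
Hence $\|j\|_2=O(1/n)$.

Bounded parts of $\hat{\mathcal T}$ have finite length. On the unbounded parts $N\to1$, and the integral of $|j|$ is at most $C(\|\Delta\|_1+\|V^1\|_2\|\Delta\|_2)$. We conclude that
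$$\|j\|_{L^1(\hat{\mathcal T})}=O(1/n),\tag{4.5}$$
uniformly on compact parameter sets.

## 5 Proofs of main results

### 5.1 Proof of Theorem 1.1

Let $t\to-i\infty$ along the imaginary axis. Then $R=N\hat p\,e^{-ng}$ and $N=1+O(t^{-2})$. By (2.6) and (2.7),
$$R=1+\frac1\lambda\Big(\frac1n(\log Q_n)'(s)+nI'(s)\Big)+O(\lambda^{-2}).$$
The distance from $t$ to $\hat{\mathcal T}$ is comparable to $|t|$. So (4.4) and (4.5) show that the coefficient of $1/\lambda$ is $O(1/n)$. Multiplying by $n$ proves the theorem. ∎

### 5.2 Proof of Theorem 1.2

The function $\log Q_n$ is concave. For (LG), $e^{ns}Z$ is jointly convex in $s$ and the variables $\log d_{ij}$. These variables have log-concave densities, and marginals of log-concave functions are log-concave [20]. For (OY), apply the same argument to Riemann sums for $Z$, which depend on finitely many Gaussian variables, and pass to the limit.

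Hence $q_n=-n^{-2}(\log Q_n)'$ is nonnegative and nondecreasing. By Theorem 1.1, $q_n\to I'$ on $(s_*,\infty)$. Since $I'(s_*+)=0$, we also have $q_n\to0$ on $(-\infty,s_*]$.

Next, $\mathbb EZ^\alpha\le e^{Cn}$ for some $\alpha>0$. For (LG), take $\alpha<\min(1,\theta)$, which gives $\mathbb EZ^\alpha\le2^{m+n}(\mathbb Ed_{11}^\alpha)^{m+n-1}$. For (OY), $\mathbb EZ=e^{\tau n/2}(\tau n)^{n-1}/(n-1)!$. By Markov's inequality, $Q_n(s_0)\to1$ for a sufficiently negative $s_0<s_*$. Integrating $q_n$ from $s_0$ gives
$$n^{-2}\log Q_n(s)\to-I(s),\qquad s\in\mathbb R.$$

Finally, for every $\epsilon>0$,
$$Q_n(s+\epsilon)-\exp(-e^{n\epsilon})\le\mathbb P(\log Z\le-ns)\le e\,Q_n(s).$$
The subtracted term is negligible at speed $n^2$. Since $I$ is continuous, letting $\epsilon\to0$ completes the proof. ∎

## Appendix A. The Airy parametrix

Put
$$\mathsf u(X)=e^{i\pi/3}\mathrm{Ai}(e^{i\pi/3}X),\qquad \mathsf v(X)=-e^{-i\pi/3}\mathrm{Ai}(e^{-i\pi/3}X),$$
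so that $\mathsf u-\mathsf v=\mathrm{Ai}(-X)$. The first row of $\Psi$ is $2\sqrt\pi\,e^{-i\pi/4}$ times
$$\begin{cases}(\mathsf u-\mathsf v,\ \mathsf v),&\text{above }\Sigma_+,\\(\mathsf u,\ \mathsf v),&\text{between the lips},\\(\mathsf u,\ \mathsf v-\mathsf u),&\text{below }\Sigma_-.\end{cases}$$
The second row is the $X$-derivative of the first. The jumps of $\Psi$ on the upper lip, the lower lip and the interval are, respectively,
$$\begin{pmatrix}1&0\\-1&1\end{pmatrix},\qquad\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}0&1\\-1&1\end{pmatrix}.$$
On the boundary of the disc, the lips are mapped close to the positive axis, one on each side. The interval is mapped to directions less than $\pi/3$ from the negative axis. The usual expansion of $\mathrm{Ai}$ therefore applies to every entry in its region, and gives
$$\Psi=X^{-\sigma_3/4}\mathsf A\big(I_2+O(X^{-3/2})\big)e^{-\frac23iX^{3/2}\sigma_3},\qquad \mathsf A=\begin{pmatrix}1&i\\-i&-1\end{pmatrix}.\tag{A.1}$$
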